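\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\rk}{rk}
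\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Lehmer's conjecture and toric rank one]{Lehmer's conjecture for abelian varieties with a prime of toric rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a geometrically simple abelian variety of dimension $g\ge2$ over a number field, with a prime of potential toric rank one. We show that its non-torsion points of degree $D$ have N\'eron--Tate height at least $D^{-3/g-o(1)}$. This replaces Masser's exponent $2g+1$ by $3/g$, three times the exponent conjectured by David and Hindry. For $g\ge4$ it proves Lehmer's conjecture $\hh(P)\ge c/D$ for $A$. In particular, Lehmer's conjecture holds for almost all hyperelliptic Jacobians of each genus $g\ge4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and let $\hh$ be the N\'eron--Tate height attached to a symmetric ample line bundle $L$. Lehmer's conjecture for $A$ predicts a constant $c>0$ with
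\begin{equation}\label{eq:lehmer}
\hh(P)\ \ge\ \frac cD
\end{equation}
for all non-torsion $P\in A(\Kbar)$, where $D=[K(P):K]$. For geometrically simple $A$, David and Hindry \cite{DH} conjecture the stronger bound $cD^{-1/g}$, which the division points of a fixed point show to be best possible. They proved it up to a power of $\log D$ when $A$ has complex multiplication, extending work of Laurent \cite{Lau} on elliptic curves. For general $A$, the bound on record is Masser's $cD^{-(2g+1)}(\log3D)^{-2g}$ \cite{Mas}, made explicit by Gaudron and R\'emond \cite{GR}. Mello \cite{Mel} recently obtained $D^{-1-o(1)}$ for elliptic curves with a supersingular prime and for their products. In the literature known to us, \eqref{eq:lehmer} is not established for any abelian variety over a number field without complex multiplication.

The arguments of \cite{Lau,DH,Mel} need an endomorphism of $A$ that reduces to a power of Frobenius. We use a prime of bad reduction instead. Following Hall \cite{Hal}, we consider the condition
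\begin{itemize}
\item[(T)] over some finite extension of $K$, the N\'eron model of $A$ has a semistable fibre of toric rank one.
\end{itemize}
This is the generic kind of bad reduction. For example, it holds for the Jacobian of a curve that reduces at some prime to a geometrically irreducible curve whose only singularity is one node.

Our main theorem gives an exponent that tends to zero as the dimension grows.

\begin{mainthm}\label{thm:main}
Let $A/K$ be geometrically simple of dimension $g\ge2$, and suppose that \textup{(T)} holds. For every $\varepsilon>0$ there is $c>0$, depending only on $A$, $K$, $L$ and $\varepsilon$, such that every non-torsion $P\in A(\Kbar)$ satisfies
$$\hh(P)\ \ge\ c\,D^{-3/g-\varepsilon},\qquad D=[K(P):K].$$
\end{mainthm}

For $g=2$ and $g=3$ the exponents are $3/2$ and $1$, where Masser has $5$ and $7$. From dimension four on we obtain \eqref{eq:lehmer} itself, in a strong form.

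\begin{corollary}\label{cor:lehmer}
Suppose that every simple factor of $A_{\Kbar}$ has dimension at least $4$ and satisfies \textup{(T)}. Then Lehmer's conjecture \eqref{eq:lehmer} holds for $A$. Moreover, for each $C$ only finitely many non-torsion $P\in A(\Kbar)$ satisfy $[K(P):K]\,\hh(P)\le C$.
\end{corollary}

\begin{corollary}\label{cor:hyp}
Let $k\ge9$. Lehmer's conjecture holds for the Jacobian of $y^2=f(x)$ for a set of density one of monic polynomials $f\in\OO_K[x]$ of degree $k$, ordered by height. It also holds for the Jacobian of $y^2=x^k-x-1$.
\end{corollary}

We do not reach the exponent $1/g$, and the method gives nothing new for elliptic curves.

The proof needs to know that small points are in general position. This holds with no hypothesis on the reduction.

\begin{mainthm}\label{thm:count}
Let $A/K$ be geometrically simple. There is $C>0$ such that, for all $N\ge1$, each divisor in $|L^N|$ on $A_{\Kbar}$ contains at most $N^g(\log3N)^C$ points of height at most $N^{-1}(\log3N)^{-C}$.
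\end{mainthm}

Theorem \ref{thm:count} is an effective Bogomolov statement, modelled on the results of Amoroso and David \cite{AD} and of Amoroso and Viada \cite{AV} for tori. Galateau \cite{Gal} proved the corresponding bound for the essential minimum on abelian varieties with a positive density of ordinary primes. That hypothesis is not known for the varieties of Theorem \ref{thm:main}, so we give a proof that avoids it. The use of Hilbert functions and the descent follow \cite{AV}; see also \cite{GM}.

Here is the idea of the proof of Theorem \ref{thm:main}, with logarithms ignored. Let $\p$ be the prime of toric rank one, $p$ its residue characteristic, and $N=D^{1/g}$. By Theorem \ref{thm:count}, a basis of $H^0(A,L^N)$ has a non-zero determinant at suitable conjugates of a small point $P$. The product formula limits how small this determinant can be at $\p$. The skeleton of $A$ at $\p$ is a circle, and above each point of the circle only about $\sqrt N$ terms of a theta series of level $N$ matter. This leads to two opposite constraints.

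First, multiplication by a power of $p$ of size $\sqrt N$ compresses each inertia orbit in the direction of the abelian part of the reduction. If the orbits had many more than $\sqrt N$ points, the determinant would be too small. So most conjugates have ramification index at most about $\sqrt N$ (Proposition \ref{prop:ram}).

Second, a conjugate with ramification index $e$ lies above a point of the circle whose denominator essentially divides $e$. Thus some $e\le\sqrt N$ sends a proportion $1/\sqrt N$ of the conjugates to the origin of the circle. Fej\'er's kernel then yields multiples $kP$, with $k\le N$, whose conjugates have a Fourier coefficient of size $1/\sqrt N$. This is just large enough for the determinant to detect, and it forces $\hh(kP)\ge1/N$ (Proposition \ref{prop:atom}). Hence $\hh(P)\ge N^{-3}$. Multiplication may lower the degree, and we control this with Hall's open image theorem and the monodromy at $\p$.

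The idea of turning ramification at one prime into $\p$-adic energy by applying $[p]$ repeatedly comes from \cite{Mel}. Determinants as a substitute in higher dimension for Baker's energy inequality \cite{Bak} appear in work of Looper \cite{Loo}. Fej\'er's kernel was brought to Lehmer's problem by Blanksby and Montgomery \cite{BM} and used at a multiplicative prime by Hindry and Silverman \cite{HS}; see \cite{LS} for abelian surfaces over function fields. Proposition \ref{prop:bias} is a quantitative case of Gubler's tropical equidistribution \cite{Gub07}, in the spirit of \cite{Yap}.

Table \ref{tab:history} compares the exponents.

\begin{table}[h!]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|l|l|}
\hline
Lower bound for $\hh(P)$ & Hypothesis on $A$ & Reference\\ \hline
$D^{-(2g+1)-o(1)}$ & none & Masser \cite{Mas,GR}\\ \hline
$D^{-1/g-o(1)}$ & simple, complex multiplication & David--Hindry \cite{DH}\\ \hline
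$D^{-1-o(1)}$ & $g=1$, a supersingular prime & Mello \cite{Mel}\\ \hline
$D^{-3/g-o(1)}$ & simple, (T) & Theorem \ref{thm:main}\\ \hline
$c/D$ & simple, (T), $g\ge4$ & Corollary \ref{cor:lehmer}\\ \hline
\end{tabular}
\vspace{4pt}
\caption{Bounds in the abelian Lehmer problem.}\label{tab:history}
\end{table}

Sections \ref{sec:det} and \ref{sec:rank} contain the global and the local estimate for determinants, and \S\ref{sec:count} proves Theorem \ref{thm:count}. The prime $\p$ enters in \S\ref{sec:theta}, and the two constraints are derived in \S\ref{sec:two}. Drops of the degree are treated in \S\ref{sec:drop}. Theorem \ref{thm:main} and its corollaries are proved in \S\ref{sec:proof}.

\section{Determinants at small points}\label{sec:det}

In this section we define the local energy of a tuple of points and bound its average by the product formula.

Replacing $L$ by $L^3$ affects only the constants in our theorems. So we assume that $L$ is very ample and that its ring of sections is generated in degree one. A basis $X_0,\dots,X_n$ of $H^0(A,L)$ embeds $A$ in $\PP^n$, sections of $L^N$ are given by forms of degree $N$, and $h^0(L^N)=(n+1)N^g$. Constants, and the meaning of ``large'', depend only on $A$, $K$, $L$ and the choices fixed along the way.

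For $Z\subseteq A(\Kbar)$ let $H_Z(N)$ be the codimension in $H^0(A_{\Kbar},L^N)$ of the space of sections vanishing on $Z$. It is non-decreasing in $N$. We call $x_1,\dots,x_r$ \emph{independent in degree $N$} if $H_{\{x_1,\dots,x_r\}}(N)=r$. Every $Z$ contains $H_Z(N)$ such points. For a line bundle $L'$ and $k\ge1$, the decomposition under the characters of $A[k]$ gives, over $\Kbar$,
\begin{equation}\label{eq:dec}
H^0(A,[k]^*L')=\bigoplus_{\alpha\in\Pic^0(A)[k]}[k]^*H^0(A,L'\otimes\alpha).
\end{equation}

Put $\CC_\infty=\CC$, and for a prime $\ell$ let $\CC_\ell$ be the completion of $\overline\QQ_\ell$, with $|\ell|=1/\ell$. Rigidify $L$ at the origin. Each embedding $\sigma$ of a number field $F\supseteq K$ into some $\CC_\ell$ gives a canonical metric $\|\cdot\|_\sigma$ on $L$ and its powers. We use the following standard facts; see \cite[\S9.5]{BG} and \cite{Gub10}.
\begin{enumerate}[label=(M\arabic*),leftmargin=*]
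\item If $x\in A(F)$ and $u\ne0$ lies in the fibre of $L^N$ at $x$, then $\sum_\sigma\log\|u\|_\sigma=-[F:\QQ]N\hh(x)$. The sum runs over all embeddings into all $\CC_\ell$.
\item If $f(x)=kx+T$ and $f^*L\cong L^N$, then the pull-back of the metric of $L$ is a constant multiple of the metric of $L^N$.
\item For finite $\ell$ the metric takes its values in $|\CC_\ell|$. For large $\ell$ the closure $\mathcal A$ of $A$ in $\PP^n$ over $\OO_K\otimes\ZZ_{(\ell)}$ is an abelian scheme, all sections of $\OO_{\mathcal A}(N)$ come from integral forms, and $\|s(x)\|=|s(x)|/\max_i|X_i(x)|^N$. The sections of supremum norm at most $1$ are then those given by integral forms.
\end{enumerate}
For a section $s\ne0$ over $F$, let $\|s\|_\sigma$ be its supremum on $A(\CC_\ell)$, and put $h(s)=[F:\QQ]^{-1}\sum_\sigma\log\|s\|_\sigma$.

When $N$ is a square, there are enough sections of bounded height.

\begin{lemma}\label{lem:basis}
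If $N=k^2$, then $H^0(A_{\Kbar},L^N)$ is spanned by sections $s$ with $h(s)\le\max_ih(X_i)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:dec} with $L'=L$. Each $L\otimes\alpha$ is the pull-back of $L$ under translation by a torsion point $T$. So the space is spanned by sections $f^*X_i$, where $f(x)=kx+T$ and $f^*L\cong L^N$. Let $c_\sigma$ be the constants of (M2). Applying (M1) at $0$ and at $T$, both of height zero, gives $\sum_\sigma\log c_\sigma=0$. As $f$ is surjective, $h(f^*X_i)=h(X_i)$.
\end{proof}

\begin{definition}
Fix an embedding $K\hookrightarrow\CC_\ell$ with $\ell$ finite, and let $\OO$ be the valuation ring of $\CC_\ell$. Given $\xx=(x_1,\dots,x_r)\in A(\CC_\ell)^r$, trivialise the fibre of $L^N$ at each $x_j$ by a vector of norm $1$. Put
$$M_N(\xx)=\bigl\{(s(x_1),\dots,s(x_r)):\ s\in H^0(A_{\CC_\ell},L^N),\ \|s\|\le1\bigr\}\subseteq\OO^r.$$
The \emph{energy} of $\xx$ in degree $N$ is
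$$\EE_N(\xx)=-\log\sup\bigl\{|\det(v_1,\dots,v_r)|:\ v_i\in M_N(\xx)\bigr\}\in[0,\infty].$$
\end{definition}

The energy does not depend on the trivialisations. Its average is small at independent points of small height.

\begin{proposition}\label{prop:energy}
There is $C_0$ with the following property. Let $N\ge4$ be a square, and let $x_1,\dots,x_r\in A(F)$ be independent in degree $N$ and of height at most $1/N$. Then, for every prime $\ell$,
$$\frac1{[F:\QQ]}\sum_{\sigma\colon F\to\CC_\ell}\EE_N(\sigma\xx)\ \le\ C_0\,r\log N.$$
\end{proposition}

\begin{proof}
The left side is unchanged if $F$ is enlarged. By Lemma \ref{lem:basis} we may assume that there are sections $s_1,\dots,s_r$ over $F$, with $h(s_i)\le\max_jh(X_j)$, such that $\Delta=\det(s_i(x_j))\ne0$. By (M1),
$$\frac1{[F:\QQ]}\sum_\sigma\log\|\Delta\|_\sigma=-N\sum_j\hh(x_j)\ge-r.$$
On the other hand, $\log\|\Delta\|_\sigma-\sum_i\log\|s_i\|_\sigma$ is at most $\log r!$ if $\sigma$ is archimedean, and at most $-\EE_N(\sigma\xx)\le0$ otherwise. Sum over $\sigma$ and use $r\le(n+1)N^g$.
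\end{proof}

\section{Ranks modulo a power}\label{sec:rank}

In this section we show how relations modulo a prime produce a large energy. Let $\OO$ be the valuation ring of $\CC_\ell$, and view $R=\OO^r$ as a ring.

\begin{definition}
For a submodule $M\subseteq R$ and $\lambda\in\OO$ with $0<|\lambda|<1$, let $\rk_\lambda M$ be the least $\rho$ such that $M\subseteq M'+\lambda R$ for some submodule $M'\subseteq R$ with $\rho$ generators.
\end{definition}

This rank is subadditive on sums of submodules. It does not increase when $M$ is multiplied by an element of $R$, or when coordinates are deleted. If the coordinates are split into blocks, it is at most the sum of the ranks of the projections to the blocks. Moreover
\begin{equation}\label{eq:rank}
\EE_N(\xx)\ \ge\ \bigl(r-\rk_\lambda M_N(\xx)\bigr)\log|\lambda|^{-1}.
\end{equation}
To see this, write $v_i=v_i'+\lambda v_i''$ with $v_i'\in M'$ and expand the determinant. The terms containing more than $\rho$ of the $v_i'$ vanish.

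The next lemma passes from $\lambda$ to $\lambda^t$ at a cost that is polynomial in $t$. Recall that a finitely generated submodule of $\OO^\rho$ is free of rank at most $\rho$.

\begin{lemma}\label{lem:raise}
Suppose that $\ell\in\lambda\OO$. Let $Y_0,\dots,Y_k\in R$, and let $M_j\subseteq R$ be the span of the monomials of degree $j$ in the $Y_i$. If $\rk_\lambda M_j\le\rho$ for $0\le j\le N$, then for every power $t$ of $\ell$,
$$\rk_{\lambda^t}M_N\ \le\ t^{k+1}\rho.$$
\end{lemma}

\begin{proof}
Let $\mathcal P_j$ be the module of forms of degree $j$ over $\OO$ in variables $U_0,\dots,U_k$. The image of $M_j$ in $R/\lambda R$ is a finitely generated submodule of a module with $\rho$ generators. So it is generated by the values at $Y$ of $\rho$ forms $b_{j,1},\dots,b_{j,\rho}\in\mathcal P_j$. Let $W\subseteq\mathcal P_N$ be spanned by the forms
$$U^ab_{j,i}^{\,t},\qquad a\in\{0,\dots,t-1\}^{k+1},\quad|a|+tj=N,\quad1\le i\le\rho.$$
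There are at most $t^{k+1}\rho$ of them. Put $J=\{f\in\mathcal P_N:f(Y)\in\lambda^tR\}$.

Each monomial of degree $N$ has the shape $U^af_0^t$, with $a$ as above and $f_0$ a monomial of some degree $j$. Choose $c_i\in\OO$ such that $f=f_0-\sum_ic_ib_{j,i}$ satisfies $f(Y)\in\lambda R$. Then $U^af^t\in J$, and
$$U^af_0^t\ \equiv\ U^af^t+\sum_ic_i^t\,U^ab_{j,i}^{\,t}\pmod{\ell\mathcal P_N}.$$
Thus $\mathcal P_N=W+J+\ell\mathcal P_N$. Iterating gives $\mathcal P_N=W+J+\ell^t\mathcal P_N=W+J$. Now evaluate at $Y$.
\end{proof}

\section{Small points on a divisor and the proof of Theorem \ref{thm:count}}\label{sec:count}

In this section we compare two estimates for the Hilbert function of $[q]V$, where $V$ is a subvariety with many small points. Geometrically, $[q]$ multiplies the degree of a section by $q^2$. At small points it behaves as if the factor were $q$.

\begin{lemma}\label{lem:frob}
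There is $C_1$ with the following property. Let $N\ge4$ be a square, $\ell\ge C_1\log N$ a prime, and $q$ a power of $\ell$. If all points of $Z\subseteq A(\Kbar)$ have height at most $1/(q^2N)$, then
$$H_{[q]Z}(N)\ \le\ 2\ell^{n+1}H_Z(qN).$$
\end{lemma}

\begin{proof}
Take $C_1>2C_0$ so large that $\ell$ is odd, unramified in $K$ and large in the sense of (M3). We may assume $Z\ne\emptyset$. Put $r=H_{[q]Z}(N)$ and $\rho=H_Z(qN)$. Choose $x_1,\dots,x_r\in Z$, defined over a number field $F\supseteq K$, such that the $qx_j$ are independent in degree $N$. Fix $\sigma\colon F\to\CC_\ell$, and let $\bar A$ be the reduction of $A$ at the induced prime of $K$.

On $\bar A$ the map $[q]$ is the Verschiebung $v\colon\bar A\to\bar A^{(1/q)}\subseteq\PP^n$ followed by the map that raises the coordinates to the power $q$. The bundle $v^*\OO(1)\otimes\OO(-q)$ is killed by $q$, so it lies in $\Pic^0$. It is symmetric, so it is also killed by $2$. Hence it is trivial, and $v$ is given by forms of degree $q$. Lift them to integral forms $\Phi_0,\dots,\Phi_n$. The map $[q]$ on $\mathcal A$ is given by forms $\Psi_i$ of degree $q^2$ with no common zero on $\mathcal A$. After scaling them by a unit, $\Psi_i\equiv\Phi_i^q$ modulo $\ell$ and the ideal of $\mathcal A$, locally at our prime.

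Give each $\sigma x_j$ coordinates of maximum norm $1$, and put $Y_i=(\Psi_i(\sigma x_j))_j\in R$. In the notation of Lemma \ref{lem:raise}, $M_N=M_N(q\sigma\xx)$ by (M3). For $j\le N$, the vectors of values of integral forms of degree $qj$ at $\sigma\xx$ form a free module of rank at most $\rho$. Modulo $\ell$, each monomial of degree $j$ in the $Y_i$ is the $q$-th power of such a vector. Since the $q$-th power is additive modulo $\ell$, we get $\rk_\ell M_j\le\rho$.

Lemma \ref{lem:raise}, with $\lambda=t=\ell$, and \eqref{eq:rank} now give
$$\EE_N(q\sigma\xx)\ge(r-\ell^{n+1}\rho)\,\ell\log\ell\qquad\text{for every }\sigma\colon F\to\CC_\ell.$$
If $r>2\ell^{n+1}\rho$, Proposition \ref{prop:energy} yields $\ell\log\ell\le2C_0\log N$, contrary to the choice of $C_1$.
\end{proof}

We use two published estimates. Let $U\subseteq\PP^n$ be reduced and of pure dimension $d$. The implied constants depend only on $n$.
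\begin{enumerate}[label=(H\arabic*),leftmargin=*]
\item (Chardin \cite{Cha}) $H_U(j)\ll j^d\deg U$ for $j\ge1$.
\item (Chardin--Philippon \cite[Cor.~3]{CP}; see \cite[\S2]{Wal} for this form) If $U$ is a union of irreducible components of an intersection of hypersurfaces of degree at most $\delta$, then $H_U(j)\gg j^d\deg U$ for $j\ge2n\delta$.
\end{enumerate}
From now on $A$ is geometrically simple. Subvarieties are taken over $\Kbar$, and $V(\eta)$ denotes the set of points of $V$ of height at most $\eta$. We first cut a single subvariety.

\begin{lemma}\label{lem:cut}
There is $C_2$ such that the following holds for large $\delta$, with $\delta^+=\lceil\delta(\log\delta)^{C_2}\rceil$. Let $V\ne A$ be an irreducible component, of dimension $d\ge1$, of the zero set of a family of sections of $L^\delta$. Then some section of $L^{\delta^+}$ vanishes on $V(1/\delta^+)$ but not on $V$.
\end{lemma}

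\begin{proof}
Let $X$ be the intersection of all effective divisors that contain $V$ and are algebraically equivalent to $L^\delta$. Then $X\ne A$, and $V$ is a component of $X$. The bundles $L\otimes\alpha$ with $\alpha\in\Pic^0(A)$ have no base points, so every translate of $X$ is the zero set of a family of sections of $L^{\delta+1}$.

Put $\Sigma=\{a:V+a\subseteq X\}=\bigcap_{x\in V}(X-x)$. If $a\in\Sigma$ and $E$ is one of the divisors defining $X$, then $E-a$ is another. So $X+a\subseteq X$, and $X+a=X$ by the descending chain condition. Thus $\Sigma$ is the stabiliser of $X$, and it is finite because $A$ is simple. By B\'ezout's theorem $|\Sigma|\le(\delta+1)^g\deg A$. Hence $|\Sigma|$ has $O(\log\delta)$ prime factors, and there is a prime $\ell\nmid|\Sigma|$ between $(\log\delta)^2$ and $2(\log\delta)^2$. Put $q=\ell^{n+2}$, and let $N$ be the least square with $N-1\ge2nq^{2g}(\delta+1)$.

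Since $\Sigma\cap A[q]=0$, the $q^{2g}$ translates that make up $U=V+A[q]$ are distinct components of $X+A[q]$. The latter is cut out in $\PP^n$ by forms of degree at most $q^{2g}(\delta+1)$. By (H2),
$$H_U\bigl(q^2(N-1)\bigr)\gg q^{2g}(q^2N)^d\deg V.$$
Apply \eqref{eq:dec} with $k=q$ and $L'=L^{N-1}$. The sections of $L^{N-1}\otimes\alpha$ that vanish on $[q]V$ have codimension at most $H_{[q]V}(N)$, as one sees by multiplying with a section of $L\otimes\alpha^{-1}$ that does not vanish on $[q]V$. Their pull-backs vanish on $U$. So $H_U(q^2(N-1))\le q^{2g}H_{[q]V}(N)$, and
\begin{equation}\label{eq:low}
H_{[q]V}(N)\gg(q^2N)^d\deg V.
\end{equation}

Let $Z=V(1/(q^2N))$, and suppose that every section of $L^{q^2N}$ vanishing on $Z$ vanishes on $V$. Then $H_{[q]V}(N)=H_{[q]Z}(N)$. As $\delta$ is large, $\ell\ge C_1\log N$, so Lemma \ref{lem:frob} and (H1) give
$$H_{[q]V}(N)\le2\ell^{n+1}H_V(qN)\ll\ell^{n+1}(qN)^d\deg V.$$
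With \eqref{eq:low} this says $\ell^{(n+2)d}\ll\ell^{n+1}$, which is false for large $\delta$. So some section of $L^{q^2N}$ vanishes on $Z$ but not on $V$. For suitable $C_2$ we have $q^2N\le\delta^+$, and we multiply this section by a power of a coordinate that does not vanish on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $E\in|L^N|$. Enlarging $E$ and $C$, we may assume that $N$ is large. Put $\delta_0=N$, $\delta_{i+1}=\delta_i^+$ and $\Delta=\delta_g$, so that $\Delta\le N(\log N)^{O(1)}$.

Let $V\subseteq E$ be irreducible of positive dimension, and let $Z_i$ be the common zero set of the sections of $L^{\delta_i}$ that vanish on $V$. Then $E\supseteq Z_0\supseteq\dots\supseteq Z_g\supseteq V$. The largest dimension of a component of $Z_i$ containing $V$ lies between $1$ and $g-1$ and does not increase with $i$. So for some $i<g$ the sets $Z_i$ and $Z_{i+1}$ have a common component $W\supseteq V$. By Lemma \ref{lem:cut}, some section of $L^{\delta_{i+1}}$ vanishes on $W(1/\delta_{i+1})\supseteq V(1/\Delta)$ but not on $W$. It does not vanish on $V$, because $W\subseteq Z_{i+1}$.

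Thus $V(1/\Delta)$ lies in a union of subvarieties of $V$ of codimension one and total degree at most $\Delta\deg V$. By induction on the dimension, $|V(1/\Delta)|\le\Delta^{\dim V}\deg V$ for every irreducible $V\subseteq E$. Summing over the components of $E$ gives $|E(1/\Delta)|\le\Delta^{g-1}N\deg A$.
\end{proof}

\section{Theta series at a prime of toric rank one}\label{sec:theta}

In this section we prove two lower bounds for the energy at the bad prime. One depends on the position of the points on the skeleton, the other on their ramification.

From now on $A$ is as in Theorem \ref{thm:main}. A finite extension of $K$ does not increase the degree of a point. So we assume that $A$ has split semistable reduction of toric rank one at a prime $\p$ of $K$, with uniformiser $\varpi$ and residue characteristic $p$. Fix an embedding $\Kbar\subset\CC_p$ inducing $\p$. Let $I\subset\Gamma=\mathrm{Gal}(\Kbar/K)$ be the corresponding inertia group, and $\breve K$ the completion of the maximal unramified extension of $K_\p$. The \emph{ramification index} of $x\in A(\Kbar)$ is $e(x)=|Ix|=[\breve K(x):\breve K]$.

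\subsection{Uniformisation}
We recall Raynaud's uniformisation; see \cite{BL} and \cite[Ch.~II--III]{FC}, and \cite[\S4]{Gub10} for the metric. Over the valuation ring of $K_\p$ there is an extension
$$0\longrightarrow\Gm\longrightarrow G\overset\psi\longrightarrow B\longrightarrow0,$$
with $B$ an abelian scheme of relative dimension $g-1$, and $A^{\mathrm{an}}=G^{\mathrm{an}}/\ZZ y$ for some $y\in G(K_\p)$. The group $G$ is the complement of the zero section in a line bundle $\mathcal N\in\Pic^0(B)$. Let $u$ be the tautological section of $\psi^*\mathcal N$, and write $|\cdot|$ for the metrics given by integral models on $B$. We choose the sign of $y$ so that $|u(y)|=|\varpi|^{c_0}$ with an integer $c_0\ge1$. Then
$$\xi(z)=\frac{\log|u(z)|}{\log|u(y)|}$$
is a homomorphism from $G(\CC_p)$ onto $\QQ$, invariant under the local Galois group. It induces $\xi\colon A(\CC_p)\to\QQ/\ZZ$, the map to the skeleton. A lift $z$ of $x\in A(\Kbar)$ is determined by $x$ and $\xi(z)$, so it is defined over $\breve K(x)$. Therefore
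\begin{equation}\label{eq:denom}
c_0\,e(x)\,\xi(x)=0\qquad\text{in }\QQ/\ZZ.
\end{equation}

Over $\CC_p$ the pull-back of $L$ to $G^{\mathrm{an}}$ is $\psi^*\mathcal M$, with $\mathcal M$ ample on $B$. There is an integer $d_0\ge1$ for which the following statements hold.
\begin{enumerate}[label=(U\arabic*),leftmargin=*]
\item The canonical metric is the model metric of $\mathcal M$ times $\exp(-a\xi^2-a'\xi)$, where $2a=d_0\log|u(y)|^{-1}$ and $a'\in\QQ\log p$.
\item Each section $s$ of $L^N$ has an expansion $s=\sum_{j\in\ZZ}\theta_ju^j$ with $\theta_j\in H^0(B,\mathcal M^N\otimes\mathcal N^{-j})$. Invariance under $y$ amounts to a bijective linear relation between $\theta_j$ and $\theta_{j+d_0N}$ for every $j$, and $\theta_0,\dots,\theta_{d_0N-1}$ can be chosen freely.
\item On each fibre of $\xi$ in $G(\CC_p)$, the supremum of $\|s\|$ is the largest of the suprema of the $\|\theta_ju^j\|$.
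\end{enumerate}
Completing the square in (U1), we find numbers $\lambda_j\in\CC_p^\times$, independent of $s$, with
\begin{equation}\label{eq:gauss}
\|\theta_ju^j\|(z)=|\lambda_j\theta_j(\psi z)|\exp\bigl(-aN(\xi(z)-\xi_j)^2\bigr),\qquad\xi_j=-\frac j{d_0N}-\frac{a'}{2a}.
\end{equation}
The fibre $\xi=\xi_j$ maps onto $B(\CC_p)$. So, by (U3), $\|s\|\le1$ if and only if $\sup|\lambda_j\theta_j|\le1$ for every $j$.

\subsection{Two local estimates}
An uneven distribution on the skeleton forces a large energy.

\begin{lemma}\label{lem:skel}
Let $N\ge2$, $r=h^0(L^N)$ and $\xx\in A(\CC_p)^r$. Then
$$\EE_N(\xx)\ \ge\ \frac{aN}{4\pi^2r}\Bigl(\sum_{i=1}^r\cos2\pi\xi(x_i)\Bigr)^2.$$
\end{lemma}

\begin{proof}
For $j\in\ZZ/d_0N\ZZ$ let $E_j$ be the space of sections whose expansion involves only indices in the class $j$. By (U2), $H^0(L^N)=\bigoplus E_j$. All the $E_j$ have the same dimension, because $\mathcal N\in\Pic^0(B)$. By \eqref{eq:gauss}, the unit ball of $H^0(L^N)$ is the sum of the unit balls of the $E_j$, and a section in the unit ball of $E_j$ satisfies
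$$\|s(x)\|\le\exp\bigl(-aN\,\mathrm{dist}(\xi(x),\xi_j)^2\bigr),$$
the distance being taken in $\mathbb R/\ZZ$.

By multilinearity it suffices to bound the determinant of $r$ sections, each in the unit ball of some $E_j$. It vanishes unless every class $j$ occurs exactly $\dim E_j$ times. In that case each term of its expansion matches the points $x_i$ with classes $j_i$ satisfying $\sum_i\cos2\pi\xi_{j_i}=0$. With $\delta_i=\mathrm{dist}(\xi(x_i),\xi_{j_i})$, this term has norm at most $\exp(-aN\sum\delta_i^2)$, and
\[\Bigl|\sum_i\cos2\pi\xi(x_i)\Bigr|\le2\pi\sum_i\delta_i\le2\pi\Bigl(r\sum_i\delta_i^2\Bigr)^{1/2}.\qedhere\]
\end{proof}

After multiplication by a power of $p$, a long inertia orbit has small rank.

\begin{lemma}\label{lem:orbit}
Let $\xx=(x_1,\dots,x_e)$ be an orbit of $I$ in $A(\Kbar)$, and let $m$ and $t$ be powers of $p$. Then, for $N\ge1$,
$$\rk_{\varpi^t}M_N(m\xx)\ \ll\ \sqrt{tN}\;t^g\,\lceil e/m\rceil.$$
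\end{lemma}

\begin{proof}
Put $F=\breve K(x_1)$, and embed its valuation ring $\OO_F$ in $R=\OO^e$ by the $e$ embeddings of $F$ over $\breve K$. If $\pi_F$ is a uniformiser, then $\OO_F/\varpi=\overline{\mathbb F}_p[\pi_F]/(\pi_F^e)$. The $m$-th powers in this ring form a subalgebra of dimension $\lceil e/m\rceil$.

Lift $x_1$ to $z\in G(F)$, and put $b=\psi(z)\in B(\OO_F)$. The conjugates of $z$ lift the $x_i$ and have the same value of $\xi$. The conjugates of $mb$ have the same reduction. At this point of the special fibre choose local parameters $w_1,\dots,w_{g-1}$ of $B$ over $\OO_{\breve K}$, and local generators of $\mathcal M$ and $\mathcal N$. Put $Y_0=1$ and $Y_i=w_i(mb)\in\OO_F$ for $1\le i\le g-1$.

On the special fibre $[m]$ factors through the $m$-th power Frobenius, so $[m]^*w_i$ is an $m$-th power there. Hence each $Y_i$ is an $m$-th power in $\OO_F/\varpi$. Lemma \ref{lem:raise} therefore applies in every degree, with $k=g-1$, $\lambda=\varpi$ and $\rho=\lceil e/m\rceil$. For $i\ge1$ we have $Y_i^{et}\in\varpi^tR$, so it follows that
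$$R_0=\{f(Y_1,\dots,Y_{g-1}):f\in\OO[[w_1,\dots,w_{g-1}]]\}\quad\text{satisfies}\quad\rk_{\varpi^t}R_0\le t^g\lceil e/m\rceil.$$

Let $\|s\|\le1$. Each $\lambda_j\theta_j$ is integral, so on our residue disc it is a local generator times an element of $\OO[[w_1,\dots,w_{g-1}]]$. By \eqref{eq:gauss}, the vector of values of $\theta_ju^j$ at the conjugates of $mz$ lies in $v_jR_0$, where $v_j\in R$ is independent of $s$ and has entries of absolute value $\exp(-aN(m\xi(z)-\xi_j)^2)$. The $\xi_j$ are spaced $1/(d_0N)$ apart, so $v_j\in\varpi^tR$ for all but $O(\sqrt{tN})$ indices $j$. The lemma follows by subadditivity.
\end{proof}

\section{Ramification and Fourier coefficients of small points}\label{sec:two}

In this section we combine the local estimates with Theorem \ref{thm:count}. We write $\Prob$ for the Haar probability measure on $\Gamma$. Energies are non-negative, so under its hypotheses Proposition \ref{prop:energy} gives, at the fixed embedding,
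\begin{equation}\label{eq:avg}
\int_\Gamma\EE_N(\gamma\xx)\,d\gamma\ \le\ C_0[K:\QQ]\,r\log N.
\end{equation}

Call $P\in A(\Kbar)$ \emph{separated} if no two distinct conjugates of $P$ differ by a torsion point. Then every $kP$ with $k\ge1$ is separated and has the same degree as $P$. The ramification of a small separated point is limited.

\begin{proposition}\label{prop:ram}
There is $C_3>0$ such that the following holds, with $Q(D)=D^{1/2g}(\log D)^{C_3}$. If $P$ is separated of large degree $D$ and $\hh(P)\le D^{-2/g}(\log D)^{-C_3}$, then
$$\Prob\bigl(e(\gamma P)\le Q(D)\bigr)\ \ge\ \tfrac34.$$
\end{proposition}

\begin{proof}
Let $C$ be as in Theorem \ref{thm:count}, let $N$ be the largest square with $N^g(\log3N)^C<D$, and put $r=h^0(L^N)$. Then $N\le D^{1/g}$ and $D/r\le(\log D)^{O(1)}$. Let $t$ and $m$ be the least powers of $p$ with
$$t\ge(\log D)^2,\qquad m\ge\sqrt{tN}\;t^g\,\frac Dr\log D.$$
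Then $m\le D^{1/2g}(\log D)^{O(1)}$. For suitable $C_3$ we have $m\le Q(D)$ and $\hh(mP)\le N^{-1}(\log3N)^{-C}$. By Theorem \ref{thm:count}, no divisor in $|L^N|$ contains all $D$ conjugates of $mP$. So there are conjugates $x_1,\dots,x_r$ of $P$ such that the $mx_j$ are independent in degree $N$.

Let $S$ be the set of conjugates $x$ of $P$ with $e(x)>m$. It is a union of orbits of $I$, and $\lceil e/m\rceil\le2e/m$ for each of them. Lemma \ref{lem:orbit} gives
$$\rho:=\rk_{\varpi^t}M_N(mS)\ll\sqrt{tN}\;t^g\,\frac Dm\le\frac r{\log D}.$$
For $\gamma\in\Gamma$ let $r_\gamma$ be the number of $j$ with $\gamma x_j\in S$. Then $\rk_{\varpi^t}M_N(m\gamma\xx)\le\rho+r-r_\gamma$, so by \eqref{eq:rank}
$$\EE_N(m\gamma\xx)\ge(r_\gamma-\rho)\,t\log|\varpi|^{-1}.$$
The mean of $r_\gamma$ is $r|S|/D$. Hence \eqref{eq:avg} gives $|S|/D\le\rho/r+O(t^{-1}\log D)\ll1/\log D$.
\end{proof}

For $x\in A(\Kbar)$ put
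$$\phi(x)=\int_\Gamma\cos2\pi\xi(\gamma x)\,d\gamma.$$
This Fourier coefficient is constant on Galois orbits. It can be large for only a few small points.

\begin{proposition}\label{prop:bias}
There is $C_4>0$ such that, for $0<\alpha\le1$ and $\Lambda_\alpha=(\log(3/\alpha))^{C_4}$, at most $\alpha^{-2g}\Lambda_\alpha$ points $x\in A(\Kbar)$ satisfy both $\phi(x)\ge\alpha$ and $\hh(x)\le\alpha^2/\Lambda_\alpha$.
\end{proposition}

\begin{proof}
Let $Z$ be the set of these points. Let $N\ge4$ be the least square with $a\alpha^2N>4\pi^2C_0[K:\QQ]\log N$, so that $N\ll\alpha^{-2}\log(3/\alpha)$. With $C$ as in Theorem \ref{thm:count}, choose $C_4$ so that
$$\alpha^2/\Lambda_\alpha\le N^{-1}(\log3N)^{-C},\qquad N^g(\log3N)^C\le\alpha^{-2g}\Lambda_\alpha$$
for all $\alpha$. It suffices to show that $Z$ lies on a divisor in $|L^N|$. Otherwise $Z$ contains $r=h^0(L^N)$ points that are independent in degree $N$. For these points, Lemma \ref{lem:skel} and the Cauchy--Schwarz inequality give
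$$\int_\Gamma\EE_N(\gamma\xx)\,d\gamma\ \ge\ \frac{aN}{4\pi^2r}\Bigl(\sum_j\phi(x_j)\Bigr)^2\ \ge\ \frac{a\alpha^2Nr}{4\pi^2}.$$
This contradicts \eqref{eq:avg}.
\end{proof}

We deduce a height bound when many conjugates lie above the origin of the skeleton. The range of $\beta$ is the one that Proposition \ref{prop:ram} will supply.

\begin{proposition}\label{prop:atom}
Let $P$ be non-torsion and separated, of large degree $D$. Suppose that $\Prob(\xi(\gamma P)=0)\ge\beta$, where $\beta\ge1/(2Q(D))$. Then
$$\hh(P)\ \gg\ \beta^4(\log D)^{-C_4}.$$
\end{proposition}

\begin{proof}
Put $k_0=\lceil2/\beta\rceil$ and $\Lambda=(\log D)^{C_4}$. Fej\'er's kernel
$$1+2\sum_{1\le k<k_0}\Bigl(1-\frac k{k_0}\Bigr)\cos2\pi k\xi$$
is non-negative, and it equals $k_0$ at $\xi=0$. Averaging it over the conjugates of $P$ gives
\begin{equation}\label{eq:fejer}
\beta k_0\ \le\ 1+2\sum_{1\le k<k_0}\max\{\phi(kP),0\}.
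\end{equation}

Suppose that $k_0^2\,\hh(P)\le(\beta/8)^2/\Lambda$. As $D$ is large, $\Lambda_\alpha\le\Lambda$ for $\beta/8\le\alpha\le1$. The orbits of the points $kP$ have $D$ elements each, and they are disjoint because their heights differ. So for such $\alpha$, Proposition \ref{prop:bias} gives
$$\#\{1\le k<k_0:\phi(kP)\ge\alpha\}\ \le\ \alpha^{-2g}\Lambda/D.$$
Taking $\alpha=\beta/8$, we see that at most $(16Q(D))^{2g}\Lambda/D\le(\log D)^{O(1)}$ values of $k$ have $\phi(kP)\ge\beta/8$. Taking $\alpha=\phi(kP)$, we see that each of them satisfies $\phi(kP)\le(\Lambda/D)^{1/2g}$. Their total contribution to \eqref{eq:fejer} thus tends to $0$ as $D\to\infty$, and
$$\beta k_0\le1+\tfrac14\beta k_0+o(1).$$
This is impossible, since $\beta k_0\ge2$. Hence $k_0^2\,\hh(P)>(\beta/8)^2/\Lambda$, and the claim follows from $k_0\le3/\beta$.
\end{proof}

\section{Conjugates that differ by torsion}\label{sec:drop}

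In this section we replace an arbitrary point by a separated one. We show that the height lost in doing so is made up for either by a drop of the degree or by divisibility of the ramification indices.

\subsection{Galois action on torsion}
Torsion points have orbits of the largest possible order of magnitude.

\begin{lemma}\label{lem:open}
If $T\in A(\Kbar)$ has finite order $k$, then $|\Gamma T|\gg k^{2g}$. Consequently $\Prob(\gamma T\in W)\ll|W|\,k^{-2g}$ for every finite set $W$.
\end{lemma}

\begin{proof}
The division algebra $\mathrm{End}(A_{\Kbar})\otimes\QQ$ acts unitally on the rational character space of the toric part at $\p$, which has dimension one. So $\mathrm{End}(A_{\Kbar})=\ZZ$.

By Serre \cite{Ser13}, after a finite extension of $K$ the Galois image in $\prod_\ell\mathrm{GL}(T_\ell A)$ is the product of the $\ell$-adic images. By Hall \cite[Thm.~1]{Hal}, the image modulo $\ell$ is $\mathrm{GSp}_{2g}(\ZZ/\ell\ZZ)$ for large $\ell$. The $\ell$-adic image then contains $\mathrm{Sp}_{2g}(\ZZ_\ell)$, by the lifting lemma of \cite{Ser86}. In particular the Mumford--Tate conjecture holds for these $\ell$, with group $\mathrm{GSp}_{2g}$. It therefore holds for all $\ell$ \cite[Thm.~4.3]{LP}, and every $\ell$-adic image is open in $\mathrm{GSp}_{2g}(\QQ_\ell)$ \cite{Bog}.

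It follows that the $\ell$-adic image has finitely many orbits, all open, on the primitive vectors of $T_\ell A$, and a single orbit for large $\ell$. So $|\Gamma T|\gg k^{2g}\prod_{\ell\mid k}(1-\ell^{-2g})\gg k^{2g}$.
\end{proof}

The roots of unity in $\Gm\subset G$ form a subgroup $\boldsymbol\mu$ of $A_\tors$, on which $\xi$ vanishes. Fix an isomorphism $\iota\colon\QQ/\ZZ\to\boldsymbol\mu$, and define an automorphism $\tau$ of $A_\tors$ by $\tau(T)=T+\iota(\xi(T))$. Then $\tau^k(T)=T+\iota(k\xi(T))$. Subgroups of inertia contain controlled powers of this transvection.

\begin{lemma}\label{lem:mono}
There is an integer $c_1\ge1$ such that every open subgroup $J\subseteq I$ of index $e$ contains an element acting on $A_\tors$ as $\tau^{c_1e}$.
\end{lemma}

\begin{proof}
Let a bar denote the image in $\mathrm{Aut}(A_\tors)$. The closed group $U\cong\widehat\ZZ$ generated by $\tau$ is normalised by $\bar I$. It suffices to show that $U'=U\cap\bar I$ has finite index $c_1$ in $U$, because $[U':U'\cap\bar J]=[U'\bar J:\bar J]$ divides $e$.

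Let $p\nmid k$. Then $I$ acts trivially on $G[k]$. The point $y$ is the sum of $\varpi^{c_0}\in\Gm$ and an integral point of $G$, and the latter is divisible by $k$ over $\breve K$. So $I$ acts on $A[k]$ through the Kummer character of $\varpi^{c_0}$. Thus its image on the torsion of order prime to $p$ is an open subgroup of the prime-to-$p$ part of $U$.

Next let $V=V_pA$, and let $\mathbf H$ be the Zariski closure of the image of $I$ in $\mathrm{GL}(V)$. The representation $V$ of $I$ is semistable and not crystalline \cite{CI}, so its monodromy operator $\mathsf N$ on $D_{\mathrm{st}}(V)$ is non-zero. We view $\mathsf N$ as a linear endomorphism of $V\otimes B_{\mathrm{dR}}$ by the comparison isomorphism. It preserves every subrepresentation of every tensor construction on $V$. By Chevalley's theorem it lies in $\mathrm{Lie}(\mathbf H)\otimes B_{\mathrm{dR}}$.

The hyperplane $V_pG$ is crystalline. So is $V/V_p\Gm$, which is the Cartier dual of the corresponding hyperplane for the dual abelian variety. Hence $\mathsf N$ kills $V_pG$ and has image in $V_p\Gm\otimes B_{\mathrm{dR}}$. It is thus a non-zero multiple of $\tau-1$, and $\tau-1\in\mathrm{Lie}(\mathbf H)$. For a Hodge--Tate representation the image of inertia is open in its Zariski closure, by a theorem of Sen (\cite{Sen}; see \cite[Thm.~1]{Ser79}). So the image of $I$ in $\mathrm{GL}(V)$ contains an open subgroup of the $p$-part of $U$.

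Finally, consider the open subgroup of $I$ that fixes $A[p]$. It acts on $T_pA$ through a pro-$p$ group, and on the torsion of order prime to $p$ through a group of order prime to $p$. Its image in $\mathrm{Aut}(A_\tors)$ is therefore the product of these two images, and contains an open subgroup of $U$.
\end{proof}

\subsection{Reduction to a separated point}
From here on $P$ is a point of degree $D$. We write $X\lesssim Y$ if $X\le c(\varepsilon)D^\varepsilon Y$ for every $\varepsilon>0$, with $c(\varepsilon)$ independent of $P$. For example, the number $d(k)$ of divisors of an integer $k\le D$ satisfies $d(k)\lesssim1$.

\begin{proposition}\label{prop:sep}
There are integers $\nu,\kappa\ge1$ and a separated point $P_0\in\nu P+A_\tors$, of degree $D_0=D/\kappa$, with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item $\nu^2\lesssim D_0^{1/g}\kappa^{2/g}$.
\item There is a set $\mathcal D$ of positive integers, with $|\mathcal D|\lesssim1$ and $\min\mathcal D\gtrsim\nu\kappa^{-2/(2g-1)}$, such that $e(\gamma P_0)$ has a divisor in $\mathcal D$ with probability at least $3/4$.
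\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma_0$ be the stabiliser of $P$ modulo torsion. Put $D_0=[\Gamma:\Gamma_0]$ and $\kappa=|\Gamma_0P|=D/D_0$. The cocycle $c(\gamma)=\gamma P-P$ defines a class in $H^1(\Gamma_0,A_\tors)$. By restriction and corestriction, its order $\nu$ divides $\kappa$. As $\nu c$ is a coboundary, some $P_0\in\nu P+A_\tors$ is fixed by $\Gamma_0$. The stabiliser of $P_0$ modulo torsion is again $\Gamma_0$. So $P_0$ is separated of degree $D_0$.

We first find a value of $c$ of large order. For $\gamma\in\Gamma_0$ let $\mu_\gamma$ be the greatest common divisor of $\nu$ and the order of $c(\gamma)$. Suppose that $\ell^j$ exactly divides $\nu$ and $1\le i\le j$, and let $c_{(\ell)}$ be the $\ell$-primary component of $c$. Then $\ell^i$ divides $\nu/\mu_\gamma$ exactly when $\gamma$ lies in the subgroup on which the cocycle $\ell^{j-i}c_{(\ell)}$ vanishes. The class of this cocycle has order $\ell^i$, so that subgroup has index at least $\ell^i$. Hence the mean of $\log(\nu/\mu_\gamma)$ over $\Gamma_0$ is at most
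$$\sum_{\ell\mid\nu}\frac{\log\ell}{\ell-1}\ \le\ \sum_{\ell\mid\nu}\log2\ \le\ \log d(\nu).$$
So some multiple $T$ of some $c(\gamma)$ has order $\mu$, where $\mu\mid\nu$ and $\mu\gtrsim\nu$. Since $c(\gamma)$ is a difference of two points of $\Gamma_0P$, we have $|\Gamma_0T|\le\kappa^2$.

(a) By Lemma \ref{lem:open}, $\mu^{2g}\ll|\Gamma T|\le D_0\kappa^2$.

(b) For $\gamma\in\Gamma$ put $e_\gamma=e(\gamma P_0)=[I:I\cap\gamma\Gamma_0\gamma^{-1}]$. Let $k_\gamma$ be the order of $\xi(\gamma T)$ and $k_\gamma'$ the order of $c_1e_\gamma\xi(\gamma T)$. Then $k_\gamma\mid\mu$, and
\begin{equation}\label{eq:gcd}
c_1\gcd(\mu,e_\gamma)\ \ge\ \gcd(k_\gamma,c_1e_\gamma)=k_\gamma/k_\gamma'.
\end{equation}
The map $\xi$ sends $A[\mu]$ onto $\mu^{-1}\ZZ/\ZZ$. So for $k\mid\mu$, exactly $k\mu^{2g-1}$ points of $A[\mu]$ are killed by $k\xi$. By Lemma \ref{lem:open},
$$\Prob(k_\gamma<\mu/Z)\ll d(\mu)/Z\qquad(Z\ge1).$$
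By Lemma \ref{lem:mono} there is $\eta\in\Gamma_0$ such that $\gamma\eta\gamma^{-1}$ acts as $\tau^{c_1e_\gamma}$. Then
$$\gamma(\eta T-T)=\iota\bigl(c_1e_\gamma\xi(\gamma T)\bigr).$$
Thus $\gamma$ sends a point of order $k_\gamma'$ in the fixed set $\Gamma_0T-T$ into $\boldsymbol\mu$. This set has at most $\kappa^2$ points. By Lemma \ref{lem:open}, a given point of order $k$ is sent into $\boldsymbol\mu$ with probability $O(k^{1-2g})$. Hence
$$\Prob(k_\gamma'>Y)\ll\kappa^2Y^{1-2g}\qquad(Y\ge1).$$
Take $Z=C'd(\mu)$ and $Y=C'\kappa^{2/(2g-1)}$, with $C'$ so large that both probabilities are at most $1/8$. By \eqref{eq:gcd}, the set $\mathcal D$ of divisors of $\mu$ that are at least $\mu/(c_1YZ)$ has the required properties.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and of the corollaries}\label{sec:proof}

In this section we assemble the results of \S\S\ref{sec:two}--\ref{sec:drop} and check the hypotheses in the examples.

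\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be non-torsion of degree $D$. We must show that $\hh(P)\gtrsim D^{-3/g}$. Take $P_0$, $\nu$, $\kappa$, $D_0$ and $\mathcal D$ from Proposition \ref{prop:sep}, so that $\hh(P)=\hh(P_0)/\nu^2$ and $D=D_0\kappa$.

Suppose first that $D_0$ is not large enough for Propositions \ref{prop:ram} and \ref{prop:atom}, or that $\hh(P_0)>D_0^{-2/g}(\log D_0)^{-C_3}$. Then $\hh(P_0)\gtrsim D_0^{-2/g}$, by Northcott's theorem in the former case. Proposition \ref{prop:sep}(a) gives
$$\hh(P)\gtrsim D_0^{-3/g}\kappa^{-2/g}\ge D^{-3/g}.$$

In the remaining case put $Q=Q(D_0)$ and $w=\max\{1,\nu\kappa^{-2/(2g-1)}\}$. Let $\mathcal S$ be the set of integers in $[1,Q]$ that have a divisor in $\mathcal D$. Then $|\mathcal S|\le Q$ and $|\mathcal S|\lesssim Q/w$. By Propositions \ref{prop:ram} and \ref{prop:sep}(b), $e(\gamma P_0)\in\mathcal S$ with probability at least $1/2$. So there is $e_0\le Q$ with
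$$\Prob\bigl(e(\gamma P_0)=e_0\bigr)\ \ge\ \beta:=\frac1{2|\mathcal S|},\qquad\beta\ge\frac1{2Q},\qquad\beta\gtrsim\frac wQ.$$
The point $P_1=c_0e_0P_0$ is non-torsion and separated of degree $D_0$. By \eqref{eq:denom}, $\Prob(\xi(\gamma P_1)=0)\ge\beta$. Proposition \ref{prop:atom} gives $\hh(P_1)\gtrsim\beta^4$. Since $w\ge1$, we obtain
$$\hh(P)=\frac{\hh(P_1)}{(c_0e_0\nu)^2}\ \gtrsim\ \frac{w^2}{\nu^2Q^6}\ \gtrsim\ D_0^{-3/g}\kappa^{-4/(2g-1)}.$$
For $g\ge2$ we have $4/(2g-1)\le3/g$, so the right side is at least $D^{-3/g}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lehmer}]
Over a finite extension of $K$ there is an isogeny $(f_i)\colon A\to\prod A_i$, with the $A_i$ geometrically simple. Choose symmetric ample bundles $L_i$ on the $A_i$. For some $k$ the bundle $L^k\otimes\bigotimes_if_i^*L_i^{-1}$ is symmetric and ample, so $k\hh(P)\ge\sum_i\hh_{L_i}(f_iP)$. If $P$ is non-torsion of degree $D$, then some $f_iP$ is non-torsion of degree at most $D$. Theorem \ref{thm:main}, with $\varepsilon=1/20$, gives $D\hh(P)\gg D^{1/5}$. This implies \eqref{eq:lehmer}. It also shows that $D\hh(P)\le C$ bounds both $D$ and $\hh(P)$, so Northcott's theorem gives the finiteness.
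\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
The Jacobian has dimension $\lfloor(k-1)/2\rfloor\ge4$. If $f$ has Galois group $S_k$, its geometric endomorphism ring is $\ZZ$ by Zarhin \cite{Zar}, so it is geometrically simple. If modulo some odd prime $f$ has one double root and no other multiple root, the curve reduces to an irreducible curve with one node, and (T) holds. Both conditions hold for a set of $f$ of density one, by Kowalski's appendix to \cite{Hal}, where the sieve for the second condition uses only primes of large norm.

The polynomial $f=x^k-x-1$ has Galois group $S_k$ over $\QQ$ \cite{Osa}. By Minkowski's theorem some prime $p$ divides its discriminant. A multiple root $x$ modulo $p$ satisfies $kx^{k-1}=1$ and $(1-k)x=k$. So $p\nmid k(k-1)$, the root is unique, and $f''(x)\ne0$. In particular $p$ is odd, and both conditions hold. In each case Corollary \ref{cor:lehmer} applies.
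\end{proof}

\begin{remark}
Theorem \ref{thm:main} has a version in terms of an obstruction index, as in \cite{DH}. Let $\omega$ be the least $N$ such that a non-zero section of $L^N$ over $K$ vanishes at the non-torsion point $P$. By Theorem \ref{thm:count}, either $\hh(P)>\omega^{-1}(\log3\omega)^{-C}$ or $D\le\omega^g(\log3\omega)^C$. In both cases $\hh(P)\gg_\varepsilon\omega^{-3-\varepsilon}$.
\end{remark}

\end{document}
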